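\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Existence and non-existence of weak solutions\\[2pt]
of the Keyfitz--Kranzer system with large data}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.3in}

{\bf Abstract:} We study distributional solutions of the strictly
hyperbolic, genuinely nonlinear system
\begin{align*}
\pa_t u+\pa_x(u^2-v)&=0,\\
\pa_t v+\pa_x\big(\tfrac13u^3-u\big)&=0,
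\end{align*}
the standard model for singular shocks. We prove that all bounded initial
data admit infinitely many global weak solutions, continuous in time with
values in $L^q_\loc\times L^{q/2}_\loc$, for any $3<q<2+\sqrt3$, and that
every singular shock is a limit of such exact solutions. On the other hand,
large compressive Riemann data admit no weak solution in $L^4\times L^2$,
even locally, and some smooth compactly supported data admit no bounded
global weak solution. The negative results assume neither self-similarity
nor any entropy condition.

\vspace{0.15in}

\emph{Keywords:} Conservation laws, Riemann problem, singular shocks,
convex integration.

\emph{AMS classification:} 35L65; 35L67; 35D30.

\section{Introduction}

In 1989, Keyfitz and Kranzer \cite{KK1} drew attention to the system
\begin{equation}\label{kk}
\begin{split}
\pa_t u+\pa_x(u^2-v)&=0,\\
\pa_t v+\pa_x\big(\tfrac13u^3-u\big)&=0,
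\end{split}
\end{equation}
which we abbreviate as $\pa_tU+\pa_xF(U)=0$, with $U=(u,v)$. Its
characteristic speeds are $u\pm1$, and it is strictly hyperbolic and
genuinely nonlinear on all of $\R^2$. If we put
\[
w=\tfrac12u^2-v,
\]
then smooth solutions are isothermal gas flows with velocity $u$ and
density $e^w$. For data of small variation, Glimm's theorem \cite{Gl}
gives global weak solutions. For large data, trouble begins with the
Riemann problem
\begin{equation}\label{riem}
U_0(x)=\begin{cases}U_l,&x<0,\\ U_r,&x>0.\end{cases}
\end{equation}
Write $[u]=u_r-u_l$, and similarly for other quantities. The Hugoniot
locus of $U_l$ is the compact curve $[w]^2+\frac1{12}[u]^4=[u]^2$, and an
open set of states $U_r$ cannot be reached by Lax shocks and rarefaction
waves.

To fill this gap, Keyfitz and Kranzer \cite{KK1,KK2} introduced
\emph{singular shocks}. These are distributions
\begin{equation}\label{sing}
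u=u_0(x-st),\qquad v=v_0(x-st)+e\,t\,\delta(x-st),
\end{equation}
where
\begin{equation}\label{se}
s=\frac{[u^2-v]}{[u]},\qquad e=s[v]-\big[\tfrac13u^3-u\big],
\end{equation}
for which the wave is overcompressive and the deficit $e$ is positive.
Schecter \cite{Sch} constructed Dafermos profiles for them, and Hsu
\cite{Hsu} proved that the profiles converge to \eqref{sing}. Since the
flux is not defined on \eqref{sing}, a singular shock solves \eqref{kk}
only in an extended sense. The available frameworks include weighted
measures \cite{KK2}, Sever's distribution solutions \cite{Sev},
generalized functions \cite{Ned}, and the integral identities of Danilov
and Shelkovich \cite{DS} as extended by Kalisch and Mitrovi\'c \cite{KM}.
A survey is given in \cite{Key}.

These works leave open a more basic question: does \eqref{kk} with large
data have a weak solution in the ordinary sense? The failure of the Lax
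construction does not decide this, because a weak solution need not be
self-similar, bounded, or of bounded variation. To our knowledge, neither
existence nor non-existence was known for the data which produce singular
shocks. The notion of solution is the following.

\begin{definition}
Let $Q=(0,T)\times(-\rho,\rho)$, where $0<T,\rho\le\infty$, and let
$U_0\in L^\infty$. A pair $U=(u,v)$ of real functions is a weak solution
of \eqref{kk} on $Q$ with data $U_0$ if $|u|^3$ and $v$ are integrable on
bounded subsets of $Q$ and
\[
\iint_Q\big(U\pa_t\zeta+F(U)\pa_x\zeta\big)\,dx\,dt
+\int U_0(x)\zeta(0,x)\,dx=0
\]
for all $\zeta\in C_c^\infty((-\infty,T)\times(-\rho,\rho))$. It is
global if $T=\rho=\infty$.
\end{definition}

We show that the answer depends on integrability. If $3<q<2+\sqrt3$, then
all bounded data have global weak solutions with $u\in L^q_\loc$ and
$v\in L^{q/2}_\loc$, and each singular shock is a limit of such solutions
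(Theorem \ref{exist}). If $q=4$, then all sufficiently large Riemann data
with $u_l\ge u_r$ have no weak solution near the origin. In particular
they have no bounded one. There are also data in $C_c^\infty$ with no
bounded global weak solution (Theorem \ref{nonexist}).

Corrections which vanish weakly, while their powers leave a prescribed
contribution in the flux, are used in \cite{KK2} and \cite[Section 3]{KM}
to build approximate solutions. We iterate corrections of this kind until
the error disappears. The iteration is a convex integration scheme
\cite{MS} based on a staircase laminate, a tool due to Faraco \cite{Far}
and developed in \cite{AFS,KMSX}. Convex integration has recently produced
bounded solutions of one-dimensional $2\times2$ systems
\cite{CVY,Kr1,Kr2}. By Theorem \ref{nonexist}, bounded constructions
cannot give large-data existence for \eqref{kk}. Our negative results rest
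on the div--curl identity \cite{Tar} applied to increments, as in
\v Sver\'ak's work on elliptic differential inclusions \cite{Sv} and in
the regularity estimates for scalar laws in \cite{GP,GJO}.

The paper is organized as follows. In Section 2 we relax \eqref{kk} to a
linear system and show how to turn a constant relaxed state into an exact
solution. Section 3 contains the existence theorem, and Section 4 the
non-existence theorem. In the Appendix we show that the sign of the
deficit cannot be reversed.

\section{Relaxed solutions}

Fix $3<q<2+\sqrt3$. In this section, constants $C$ depend only on $q$.
Consider the linear system
\begin{equation}\label{lin}
\pa_tu+\pa_xf=0,\qquad \pa_tv+\pa_xg=0
\end{equation}
for $Z=(u,v,f,g)$. It is solved by
$\nabla^\perp\Psi:=(\pa_x\Psi,-\pa_t\Psi)$ for every $\R^2$-valued $\Psi$.
A solution of \eqref{lin} solves \eqref{kk} if it takes values in
$K=\{(U,F(U)):U\in\R^2\}$. Put
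\[
m_2=f+v,\quad m_3=3(g+u),\quad w=\tfrac12(f-v),\quad
R=m_2-u^2,\quad S=m_3-3um_2+2u^3.
\]
One may think of $R$ and $S$ as the variance and the third central moment
of $u$. We write $Z=\langle u,w,R,S\rangle$. These are global coordinates,
because
\begin{equation}\label{coord}
v=\tfrac12(u^2+R)-w,\qquad f=\tfrac12(u^2+R)+w,\qquad
g=\tfrac13(u^3+3uR+S)-u.
\end{equation}
We have $K=\{R=S=0\}$, and $w=\frac12u^2-v$ on $K$.

The bound $q<2+\sqrt3$ allows us to choose $c>0$ with
\[
1-2/q<c^2<2\sqrt3-3 .
\]
The second inequality means that $3-6c^2-c^4>0$. Choose
$\kappa\in(0,2c]$ with $3-6c^2-c^4>4c\kappa$. Then choose $\tau_0>0$ so
small that $(1+2\tau_0)c^2\le1$, $3\tau_0(1+\tau_0)c<\kappa$, and
\[
\Lambda:=(1+\tau_0)(1-\tau_0c^2)>1,\qquad
\lambda:=\frac{\Lambda^{q/2}}{1+\tau_0}<1.
\]
The last condition can be met since $\frac q2(1-c^2)<1$. For $R>0$ let
$k=|S|R^{-3/2}$, and define the open set $\cA=\{R>0,\ k<\kappa\}$. We
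measure the error of a state by
\[
\cE(Z)=\begin{cases}
0,&Z\in K,\\
R^{q/2},&Z\in\cA,\\
\lambda^{-1}(2k/\kappa)^{q-2}R^{q/2},&R>0,\ k\ge\kappa.
\end{cases}
\]
Since $q/3\le q-2$, for $R>0$ we have
\begin{equation}\label{Ebound}
C^{-1}\big(R^{q/2}+|S|^{q/3}\big)\le\cE(Z)
\le C\big(R^{q/2}+R\,|S/R|^{q-2}\big).
\end{equation}
Finally, put $d(Z,Z')=|u-u'|^q+|w-w'|^{q/2}$.

\begin{lemma}\label{split}
Every $Z$ with $R>0$ can be written as $Z=\theta Z_1+(1-\theta)Z_2$, where
$0<\theta<1$, $Z_1\in K$, $Z_2\in\cA$, $Z_1-Z_2=(B,sB)$ for some
$B\in\R^2$ and $s\in\R$, and
\begin{gather}
(1-\theta)\cE(Z_2)=\lambda\cE(Z),\label{s1}\\
\theta\,d(Z_1,Z)+(1-\theta)\,d(Z_2,Z)
\le C\big(\cE(Z)+\cE(Z)^{1/2}\big).\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
For $b,\omega\in\R$ and $\tau>0$, let
\[
Z_1=\langle u+b,w+\omega,0,0\rangle,\qquad Z_2=Z+\tau(Z-Z_1),\qquad
\theta=\frac{\tau}{1+\tau}.
\]
Consider the quadratic form
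$\cD(Z)=ug-vf=\frac13um_3-\frac14m_2^2-u^2+w^2$. For $a\in\R$, the affine
map
\[
(u,m_2,m_3,w)\mapsto(u-a,\ m_2-2au+a^2,\ m_3-3am_2+3a^2u-a^3,\ w)
\]
preserves $R$, $S$, and the value of $\cD$ on differences. Hence we may
compute with $u=0$, and we find
\begin{gather*}
12\,\cD(Z_1-Z)=12\omega^2-\big(3R^2-6Rb^2-b^4+4bS+12b^2\big),\\
u_2=u-\tau b,\qquad w_2=w-\tau\omega,\qquad R_2=(1+\tau)(R-\tau b^2),\\
S_2=(1+\tau)\big(S+3\tau bR-\tau(1+2\tau)b^3\big).
\end{gather*}
If $\cD(Z_1-Z)=0$ and $(u_1,v_1)\ne(u,v)$, then
$Z_1-Z_2=(1+\tau)(Z_1-Z)$ has the form $(B,sB)$.

Suppose first that $k<\kappa$. Take $\tau=\tau_0$ and $b=\pm c\sqrt R$,
with the sign chosen so that $bS\le0$. Then
\[
0<(3-6c^2-c^4-4c\kappa)R^2\le3R^2-6Rb^2-b^4+4bS+12b^2\le3R^2+12R,
\]
so $\cD(Z_1-Z)=0$ for some $\omega\in(0,R/2+\sqrt R\,]$. Also $u_1\neq u$
and $R_2=\Lambda R$. Since $2\le3-(1+2\tau_0)c^2\le3$ and $bS\le0$,
\[
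|S_2|\le(1+\tau_0)\max\{\kappa-2\tau_0c,\ 3\tau_0c\}\,R^{3/2}
<\kappa R^{3/2}<\kappa R_2^{3/2}.
\]
Thus $Z_2\in\cA$, and \eqref{s1} holds by the definition of $\lambda$. The
left side of \eqref{s2} is at most $C(R^{q/2}+R^{q/4})$.

Suppose now that $k\ge\kappa$. Take $b=0$, $\omega=R/2$ and
$1+\tau=(2k/\kappa)^2$. Then $\cD(Z_1-Z)=0$ and $v_1-v=-R\neq0$. Moreover
$R_2=(1+\tau)R$ and $|S_2|R_2^{-3/2}=\kappa/2$. This gives $Z_2\in\cA$ and
\eqref{s1}. Finally, $d(Z_1,Z)\le R^{q/2}$ and $d(Z_2,Z)\le\cE(Z_2)$,
which gives \eqref{s2}.
\end{proof}

To obtain solutions which are continuous in time, we avoid discontinuities
along lines $t=\mathrm{const}$.

\begin{definition}
A segment is oblique if it does not lie in a line $t=\mathrm{const}$. A
cell is a bounded open set $P\subset\R^2$ whose boundary is a finite union
of oblique segments. We write $P(t)=\{x:(t,x)\in P\}$. A function on $P$
is simple if it is constant on each of finitely many disjoint cells which
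cover $P$ up to finitely many oblique segments.
\end{definition}

A simple function, extended by zero, belongs to $C(\R;L^p(\R))$ for every
$p<\infty$. The next lemma is a version of the usual lamination
construction (see \cite{MS}) with control on every time slice.

\begin{lemma}\label{osc}
Let $Z=\theta Z_1+(1-\theta)Z_2$, with $0<\theta<1$ and $Z_1-Z_2=(B,sB)$.
Let $P$ be a cell and $\eta>0$. There are a Lipschitz map $\Psi$, supported
in $P$, with $|\Psi|\le\eta$, and disjoint sets $P_1,P_2\subset P$ with the
following properties. The function $\tilde Z=Z+\nabla^\perp\Psi$ is simple,
$\tilde Z=Z_1$ on $P_1$, $|\tilde Z-Z_2|\le\eta$ on $P_2$, and $\tilde Z=Z$
elsewhere. For all $t$,
\[
\Big||P_1(t)|-\frac\theta2|P(t)|\Big|
+\Big||P_2(t)|-\frac{1-\theta}2|P(t)|\Big|\le\eta .
\]
\end{lemma}

\begin{proof}
Use the coordinates $y=x-st$ and $z=y+t$. For small $\gamma\in(0,\theta)$
with $\gamma/\theta$ irrational, put
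\[
\chi=\max\big\{0,\ \min\{1+(1-\theta)y,\ 1-\theta y-\gamma|z|\}\big\}.
\]
The support of $\chi$ is a triangle. It fills half of a rectangle with
sides $1/(\theta(1-\theta))$ in $y$ and $2/(\gamma(1-\theta))$ in $z$. The
part $y<-\gamma|z|$ has the fraction $\theta$ of the area of the triangle,
and there $Z+\nabla^\perp(B\chi)=Z_1$. On the rest of the triangle,
$Z+\nabla^\perp(B\chi)=Z_2+O(\gamma)$. All edges are oblique.

Extend $\chi$ periodically by tiling the plane with this rectangle. Let
$\Psi=n^{-1}B\chi(ny,nz)$ on those closed rescaled triangles which lie in
$P$, and $\Psi=0$ elsewhere. The lines $t=\mathrm{const}$ have direction
$(1,1)$ in the $(y,z)$-plane, which is irrational with respect to the
period lattice. By Weyl's theorem, long segments in this direction are
equidistributed modulo the lattice, uniformly in their position. Each
$P(t)$ consists of a bounded number of intervals. Since $\pa P$ is oblique,
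the triangles meeting $\pa P$ occupy a length $O(1/n)$ of each time slice.
The claim follows for large $n$.
\end{proof}

\begin{prop}\label{cell}
Let $Z^0$ be a constant state with $R>0$, let $P$ be a cell, and let
$\eta>0$. There is a continuous map $\Psi$, vanishing outside $P$, such
that $\nabla^\perp\Psi\in C(\R;L^1(\R))$ and $Z=Z^0+\nabla^\perp\Psi$ lies
in $K$ almost everywhere in $P$. Moreover $u-u^0\in C(\R;L^q(\R))$,
$w-w^0\in C(\R;L^{q/2}(\R))$, and for all $t$
\begin{equation}\label{cellest}
\int_{P(t)}d(Z,Z^0)\,dx\le C\big(\cE(Z^0)+\cE(Z^0)^{1/2}\big)|P(t)|+\eta,
\qquad\int_{P(t)}(v-v^0)\,dx=0.
\end{equation}
\end{prop}

\begin{proof}
Fix $\nu$ with $\frac{1+\lambda}2<\nu<1$, and let $\eta'>0$ be small. We
construct simple functions $Z^j=Z^0+\nabla^\perp\Psi^j$ on $P$, with values
in $K\cup\{R>0\}$, starting from $\Psi^0=0$. To pass from $Z^j$ to
$Z^{j+1}$, apply Lemmas \ref{split} and \ref{osc} in each of the finitely
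many cells where $Z^j$ is a constant with $R>0$. Put
$e_j(t)=\int_{P(t)}\cE(Z^j)\,dx$. The function $\cE$ is continuous on the
open set $\cA$. Hence, if the errors in Lemma \ref{osc} are small enough,
\eqref{s1}, \eqref{s2} and the Cauchy--Schwarz inequality give, for all $t$,
\begin{gather*}
|\Psi^{j+1}-\Psi^j|\le\eta'\nu^j,\qquad
e_{j+1}(t)\le\tfrac{1+\lambda}2\,e_j(t)+\eta'\nu^j,\\
\int_{P(t)}d(Z^{j+1},Z^j)\,dx
\le C\big(e_j(t)+|P(t)|^{1/2}e_j(t)^{1/2}\big)+\eta'\nu^j.
\end{gather*}
It follows that $e_j(t)\le C\nu^j(\cE(Z^0)|P(t)|+\eta')$. The last integral
is therefore at most
\[
C\nu^{j/2}\Big(\big(\cE(Z^0)+\cE(Z^0)^{1/2}\big)|P(t)|
+\eta'+(\eta'|P(t)|)^{1/2}\Big).
\]
By Minkowski's inequality, $u^j-u^0$ converges in $L^q(\R)$ and $w^j-w^0$
converges in $L^{q/2}(\R)$, uniformly in $t$. For small $\eta'$ the limits
satisfy the inequality in \eqref{cellest}. By \eqref{Ebound}, $R^j\to0$ in
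$L^{q/2}(P(t))$ and $S^j\to0$ in $L^{q/3}(P(t))$, uniformly in $t$. Since
$q>3$, \eqref{coord} shows that $Z^j-Z^0$ converges in $C(\R;L^1(\R))$, and
that the limit of $Z^j$ lies in $K$ on $P$. The maps $\Psi^j$ converge
uniformly. The identity in \eqref{cellest} holds for each $Z^j$, hence in
the limit.
\end{proof}

\section{Weak solutions for the Keyfitz--Kranzer system}

By Proposition \ref{cell}, it remains to find suitable piecewise constant
solutions of \eqref{lin} with $R>0$.

\begin{thm}\label{exist}
Let $3<q<2+\sqrt3$.

{\bf a)} For every $U_0\in L^\infty(\R;\R^2)$, system \eqref{kk} has
infinitely many global weak solutions
\begin{equation}\label{class}
(u,v)\in C\big([0,\infty);L^q_\loc(\R)\times L^{q/2}_\loc(\R)\big)
\end{equation}
with $U(0,\cdot)=U_0$.

{\bf b)} Let $U_0$ be given by \eqref{riem}, with $u_l\ne u_r$ and $e>0$ in
\eqref{se}. For each small $\sigma>0$ there is a global weak solution
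$(u^\sigma,v^\sigma)$ of class \eqref{class} with data $U_0$, which equals
$U_0(x-st)$ outside the wedge $W=\{|x-st|<\sigma t\}$. For each $t\geq0$,
as $\sigma\to0$,
\[
u^\sigma(t,\cdot)\to u_0(\cdot-st)\ \text{ in }L^1_\loc,\qquad
v^\sigma(t,\cdot)\rightharpoonup v_0(\cdot-st)+e\,t\,\delta(\cdot-st)
\ \text{ as measures.}
\]
\end{thm}

\begin{proof}
{\bf a)} Constants may now depend on $\|U_0\|_\infty$. We first triangulate
the half-plane $t>0$. For $j,l\in\mathbb Z$, cut the box
$2^j\le t\le2^{j+1}$, $2^{j+1}l\le x\le2^{j+1}(l+1)$ into three triangles
by joining the midpoint of its lower side to its upper corners. Then move
each vertex $(t,x)=(2^j,2^jl)$ with $l$ odd to $(\frac98 2^j,2^jl)$. The
resulting triangulation is locally finite and has oblique edges. Its
triangles have finitely many shapes, and diameters comparable to $t$.

Let $\Phi$ be the piecewise affine interpolant, at the vertices, of the
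Lipschitz function
\[
\int_0^xU_0(y)\,dy-\frac12\int_{x-t}^{x+t}F(U_0(y))\,dy.
\]
Then $\hat Z=\nabla^\perp\Phi$ is bounded. If $x_0$ is a Lebesgue point of
$U_0$, the displayed function is differentiable at $(0,x_0)$, and hence
\begin{equation}\label{nt}
\hat Z(t,x)\to\big(U_0(x_0),F(U_0(x_0))\big)\in K
\quad\text{as }(t,x)\to(0,x_0)\text{ non-tangentially.}
\end{equation}

Next we make $R$ positive. Let $\hat R,\hat S$ be the coordinates of
$\hat Z$, and let $\operatorname{dist}$ denote the distance of the
hyperbolic metric $t^{-2}(dt^2+dx^2)$. For small $\gamma>0$, put
\[
m(p)=\sup_{p'=(t',x')}\big(|\hat R(p')|+|\hat S(p')|+\min\{t',1\}\big)
e^{-\gamma\operatorname{dist}(p,p')},
\]
where $p'$ ranges over the open triangles. Then $0<m\le C$. At a Lebesgue
point $x_0$ we have $m(t,x_0)\to0$ as $t\to0$. Indeed, \eqref{nt} applies
to the points $p'$ within a fixed distance $L$ of $(t,x_0)$, and the other
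points contribute at most $Ce^{-\gamma L}$.

On a triangle $T$ we have $m=(1+O(\gamma))m_T$, where $m_T=\sup_Tm$.
Therefore the piecewise affine interpolant $\psi$ of the function $tm$
satisfies
\[
\pa_t\psi=(1+O(\gamma))m_T,\qquad \pa_x\psi=O(\gamma m_T)\qquad\text{on }T.
\]
For $\mu\in[3,4]$, let $Z^\mu=\nabla^\perp\big(\Phi-(\mu\psi,0)\big)$.
Compared with $\hat Z$, the component $f$ is increased by
$(\mu+O(\gamma))m_T$, the component $u$ changes by $O(\gamma m_T)$, and
$v,g$ are unchanged. We have $|\hat R|+|\hat S|\le m_T$ on $T$. So, once
$\gamma$ is fixed small enough, the state $Z^\mu$ satisfies
\[
m_T\le R\le6m_T,\qquad|S|\le Cm_T\qquad\text{on }T.
\]
By \eqref{Ebound}, $\cE(Z^\mu)\le Cm_T$ on $T$.

Apply Proposition \ref{cell} in each triangle, with errors $\eta_T$ such
that $\sum_T\eta_T<\infty$. We obtain a solution $Z$ of \eqref{lin} in
$t>0$ with values in $K$. Since $v=\frac12u^2-w$, it has the continuity
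required in \eqref{class} for $t>0$. For every $\rho>0$, \eqref{cellest}
and dominated convergence give
\[
\int_{-\rho}^{\rho}d(Z,Z^\mu)(t,x)\,dx
\le C\int_{-\rho-Ct}^{\rho+Ct}m(t,x)^{1/2}dx
+\sum_{T(t)\ne\emptyset}\eta_T\longrightarrow0\quad\text{as }t\to0.
\]
Also $Z^\mu(t,\cdot)\to(U_0,F(U_0))$ boundedly and almost everywhere. Thus
$U$ is of class \eqref{class} with $U(0,\cdot)=U_0$, and so it is a global
weak solution.

The solution $Z=(U,F(U))$ determines its continuous potential up to a
constant. At the vertices this potential equals $\Phi-(\mu tm,0)$. As $tm$
is not constant on the vertices, different values of $\mu$ give different
solutions.

\medskip
{\bf b)} We use a fan with one intermediate state, as in \cite{CDK}. The
state is that of \cite{HLL}, namely $Z_*=(U_*,F_*)$ with
\[
U_*=\frac{U_l+U_r}2+\frac{s[U]-[F(U)]}{2\sigma},\qquad
F_*=F(U_l)+(s-\sigma)(U_*-U_l).
\]
Then also $F(U_r)-F_*=(s+\sigma)(U_r-U_*)$. Hence the function equal to
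$Z_*$ in $W$, and to $(U_l,F(U_l))$ and $(U_r,F(U_r))$ on the two sides of
$W$, solves \eqref{lin}. By \eqref{se}, $s[U]-[F(U)]=(0,e)$. As
$\sigma\to0$ we therefore have $u_*,f_*=O(1)$ and
\[
v_*=\frac e{2\sigma}+O(1),\qquad R_*=\frac e{2\sigma}+O(1),\qquad
w_*,\,g_*,\,S_*=O(1/\sigma).
\]
For small $\sigma$ it follows that $Z_*\in\cA$ and
$\cE(Z_*)=O(\sigma^{-q/2})$.

Cut $W$ into cells by the lines $x=(s+1)t-j$, $j=1,2,\dots$, and apply
Proposition \ref{cell} in each cell, with errors whose sum is at most $1$.
This gives $(u^\sigma,v^\sigma)$. For fixed $t$ we have $|W(t)|=2\sigma t$
and
\[
\int_{W(t)}\big(|u^\sigma-u_*|^q+|w^\sigma-w_*|^{q/2}\big)dx
=O(\sigma^{1-q/2}).
\]
By H\"older's inequality, $\int_{W(t)}|u^\sigma|\,dx=O(\sigma^{1/2})$ and
$\int_{W(t)}|v^\sigma|\,dx=O(1)$. By \eqref{cellest},
$\int_{W(t)}v^\sigma dx=2\sigma tv_*\to et$. Since $W(t)$ shrinks to the
point $st$, the proof is complete.
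\end{proof}

\section{Higher integrability and the non-existence of solutions}

At large amplitude the linear term in the flux becomes negligible. We
therefore consider \eqref{lin} with
\begin{equation}\label{eps}
v=\tfrac12u^2-w,\qquad f=\tfrac12u^2+w,\qquad g=\tfrac13u^3-\eps u,
\end{equation}
and call this the $\eps$-system. Weak solutions are defined as before, and
$\eps=1$ gives \eqref{kk}. If $(u,w)$ solves \eqref{kk} and $A,\rho>0$, then
\begin{equation}\label{scale}
\tilde u(t,x)=A^{-1}u(\rho t/A,\rho x),\qquad
\tilde w(t,x)=A^{-2}w(\rho t/A,\rho x)
\end{equation}
solves the $\eps$-system with $\eps=A^{-2}$. Weak solutions of each
$\eps$-system are preserved by the Galilean transformations
\begin{equation}\label{gal}
(u,w)(t,x)\mapsto\big(u(t,x+c_1t)-c_1,\ w(t,x+c_1t)-c_2\big).
\end{equation}
If two states $Z,Z'$ satisfy \eqref{eps} with parameters $\eps,\eps'$, then
the form $\cD=ug-vf$ satisfies
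\begin{equation}\label{det}
\cD(Z-Z')=(w-w')^2+\tfrac1{12}(u-u')^4-(u-u')(\eps u-\eps'u').
\end{equation}

We shall use the following div--curl identity. Let $u\in L^4$,
$v,f\in L^2$ and $g\in L^{4/3}$ solve \eqref{lin} in a rectangle, and let
$\pa_x\phi=u$, $\pa_t\phi=-f$. Then $\phi\in W^{1,2}\subset L^4$. For
$\zeta\in C_c^\infty$, mollification shows that $\zeta\phi$ may be used as
a test function in the second equation. Thus
\begin{equation}\label{dc}
\iint\zeta\,\cD(Z)=-\iint\phi\,(v\,\pa_t\zeta+g\,\pa_x\zeta).
\end{equation}
To include the initial line, we always extend a weak solution to $t<0$ by
$(u,v)=U_0(x)$ and $f=g=0$. The extension solves \eqref{lin}.

Let $Q_r=(0,r)\times(-r,r)$. For $h>0$ and a function $\varphi$, write
$\varphi^+(t,x)=\varphi(t,x+h)$ and $\Delta\varphi=\varphi^+-\varphi$. Put
\[
a(t,x)=\frac1h\int_0^hu(t,x+y)\,dy,\qquad
D_h=(\Delta w)^2+\tfrac1{12}(\Delta u)^4,
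\]
and let $a_0$ be the same average of $u_0$.

\begin{lemma}\label{identity}
Let $(u,w)$ be a global weak solution of the $0$-system whose data are
bounded, and constant near $-\infty$ and near $+\infty$. Suppose that
$\iint_{Q_r}(u^4+w^2)\le Mr^2$ for some $M$ and all $r\ge1$. Then, for every
$h>0$,
\begin{equation}\label{Bh}
\int_0^\infty\!\!\int_\R D_h\,dx\,dt
=B_h:=-h\int_\R a_0\,(\Delta v_0-a_0\Delta u_0)\,dx.
\end{equation}
In particular:
\begin{itemize}
\item[(i)] if $U_0=0$, then the solution vanishes;
\item[(ii)] if $U_0$ is given by \eqref{riem}, then $[w]=0$ and $[u]\ge0$;
\item[(iii)] if $U_0\in C_c^\infty$, then $\int u_0v_0'\,dx\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\R^2$ we have $h\pa_xa=\Delta u$ and $h\pa_ta=-\Delta f$, so we may
apply \eqref{dc} to $\Delta Z$ with $\phi=ha$. By \eqref{det},
$\cD(\Delta Z)=D_h$ for $t>0$, while $\cD(\Delta Z)=0$ for $t<0$. Moreover
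$a^3\in W^{1,1}_\loc$, and hence
\[
\iint a^2(\Delta u\,\pa_t\zeta+\Delta f\,\pa_x\zeta)
=\frac h3\iint\big(\pa_x(a^3)\,\pa_t\zeta-\pa_t(a^3)\,\pa_x\zeta\big)=0.
\]
Together these give
\begin{equation}\label{key}
\iint_{t>0}\zeta D_h=-h\iint_{\R^2}a\,\big((\Delta v-a\Delta u)\,\pa_t\zeta
+(\Delta g-a\Delta f)\,\pa_x\zeta\big).
\end{equation}
For $t>0$, put $\alpha=u^+-a$ and $\beta=u-a$. By \eqref{eps},
\begin{align*}
\Delta v-a\Delta u&=\tfrac12(\alpha^2-\beta^2)-\Delta w,\\
\Delta g-a\Delta f&=\tfrac13(\alpha^3-\beta^3)
+\tfrac12a(\alpha^2-\beta^2)-a\Delta w.
\end{align*}
So for $t>0$ the integrand on the right of \eqref{key} is bounded by
\[
C|\nabla\zeta|\,\big(1+u^2+(u^+)^2+a^2\big)E_h,\qquad
E_h:=|\Delta w|+\alpha^2+\beta^2.
\]

Fix $H>0$ and let $0<h\le H$. The constants below are independent of $h$
and $r$. Choose $0\le\zeta\le1$, equal to $1$ on $[-r,r]^2$, supported in
$(-2r,2r)^2$, with $|\nabla\zeta|\le C/r$. For large $r$, the part $t<0$ of
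the right side of \eqref{key} equals $B_h$, and $|B_h|\le C$. By the growth
assumption, the norm of $1+u^2+(u^+)^2+a^2$ in $L^2(Q_{2r})$ is at most
$Cr$. Therefore
\begin{equation}\label{cacc}
\Big|\iint_{t>0}\zeta D_h-B_h\Big|\le C\|E_h\|_{L^2(Q_{2r}\setminus Q_r)}.
\end{equation}

Let $X(r)=1+\sup_{0<h\le H}\iint_{Q_r}D_h$. By Jensen's inequality,
\[
\beta^4\le\frac1h\int_0^h|u(t,x+y)-u(t,x)|^4\,dy,
\]
and $\alpha=\beta+\Delta u$. Hence $\iint_{Q_r}E_h^2\le CX(r)$, and
\eqref{cacc} gives $X(r)\le C_1X(2r)^{1/2}$ for large $r$, with some
$C_1\ge1$. Iterating, and using $X(r)\le Cr^2$, we obtain
\[
X(r)\le C_1^2\lim_{j\to\infty}X(2^jr)^{2^{-j}}=C_1^2.
\]
Thus $E_h$ is square integrable on the half-plane. Letting $r\to\infty$ in
\eqref{cacc} proves \eqref{Bh}. In particular, $B_h\ge0$.

If $U_0=0$, then $D_h=0$ for all $h$. The solution is independent of $x$,
hence zero by \eqref{lin}. For Riemann data, direct integration gives
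\[
B_h=h^2\Big(\frac{u_l+u_r}2\,[w]+\frac{[u]^3}{12}\Big).
\]
The transformations \eqref{gal} preserve the hypotheses, $[u]$ and $[w]$,
and give $u_l+u_r$ an arbitrary value. This proves (ii). For
$U_0\in C_c^\infty$ we have $h^{-2}B_h\to-\int u_0v_0'\,dx$ as $h\to0$,
which proves (iii).
\end{proof}

\begin{lemma}\label{compact}
Let $\eps_n\to0$ and $r_n\to\infty$. Let $(u_n,w_n)$ be weak solutions of
the $\eps_n$-system on $Q_{r_n}$ whose data are uniformly bounded and
converge almost everywhere. Suppose that
\[
\iint_{Q_r}(u_n^4+w_n^2)\le r^2\qquad\text{for }1\le r\le r_n.
\]
Then a subsequence converges in $L^4(Q_r)\times L^2(Q_r)$ for every $r$.
The limit is a global weak solution of the $0$-system with the limiting
data, and it satisfies the same bound for all $r\geq1$.
\end{lemma}

\begin{proof}
Let $\phi_n$ be the potentials of the extended solutions, normalized to
have mean zero on $Q_1$. They are bounded in $W^{1,2}_\loc(\R^2)$, so a
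subsequence converges in $L^4_\loc$. Apply \eqref{dc} to $Z_n-Z_{n'}$ with
a fixed $\zeta\ge0$. By \eqref{det} and the local bounds on $v_n$ and $g_n$
in $L^{4/3}$,
\[
\iint_{t>0}\zeta\Big((w_n-w_{n'})^2+\tfrac1{12}(u_n-u_{n'})^4\Big)
\le C_\zeta\big(\|\phi_n-\phi_{n'}\|_{L^4(\operatorname{supp}\zeta)}
+\eps_n+\eps_{n'}\big).
\]
The subsequence is therefore Cauchy, and we may pass to the limit in the
weak formulation.
\end{proof}

We do not assume any quantitative bound on the solutions to be excluded.
The next lemma supplies one near the origin, in terms of the data alone. Put
\[
Q(r,A)=(0,r/A)\times(-r,r),\qquad
G(r,A)=\frac1{A^3r^2}\iint_{Q(r,A)}(u^4+w^2).
\]
For the rescaled solution \eqref{scale} we have
$\iint_{Q_r}(\tilde u^4+\tilde w^2)=r^2G(\rho r,A)$.

\begin{lemma}\label{apriori}
There is an absolute constant $N\ge2$ with the following property. Let
$\mu\ge1$, let $j\ge0$ be an integer, and put $A=2^jN\mu$. Let $(u,v)$ be a
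weak solution of \eqref{kk} on $Q(\rho_0,A)$ with $|u_0|\le\mu$ and
$|w_0|\le\mu^2$. If $G(r,A)\le1$ for $\rho_0/N\le r\le\rho_0$, then
\[
G(r,N\mu)\le1\qquad\text{for }0<r\le(2N)^{-j}\rho_0.
\]
\end{lemma}

\begin{proof}
We claim that for some $N\geq 2$ the implication
\begin{equation}\label{decay}
G(r,A)\le1\ \text{ for }\rho\le r\le N\rho
\quad\Longrightarrow\quad G(\rho,A)\le\tfrac1{32}
\end{equation}
holds for all $\rho>0$, $\mu\geq1$, $A\ge N\mu$, and all solutions on
$Q(N\rho,A)$ with data as above. Otherwise, take a counterexample for each
$N=n$ and rescale it by \eqref{scale}. We obtain a sequence as in Lemma
\ref{compact}, with $r_n=n$, $\eps_n\le n^{-2}$, and data tending to zero.
Its limit satisfies $\iint_{Q_1}(u^4+w^2)\ge\frac1{32}$. This contradicts
Lemma \ref{identity} (i).

Apply \eqref{decay} with $\rho=\rho_0/N$. For $\rho/2\le r\le\rho$ we get
$G(r,A)\le4G(\rho,A)\le1$. We may therefore apply \eqref{decay} at $\rho/2$,
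and so on. It follows that $G(r,A)\le1$ for all $r\le\rho_0$, and then that
$G(r,A)\le\frac1{32}$ for all $r\le\rho_0/N$. Since
$Q(r,A/2)\subset Q(2r,A)$,
\[
G(r,A/2)\le32\,G(2r,A)\le1\qquad\text{for }r\le\rho_0/(2N).
\]
Halving $A$ in this way $j$ times proves the lemma.
\end{proof}

We can now prove the negative results.

\begin{thm}\label{nonexist}
{\bf a)} There is an absolute constant $L$ such that, if
\[
u_l\ge u_r\qquad\text{and}\qquad(u_l-u_r)^2+|w_l-w_r|\ge L,
\]
then the Riemann problem \eqref{kk}, \eqref{riem} has no weak solution
$(u,v)\in L^4(Q)\times L^2(Q)$ on any rectangle
$Q=(0,T)\times(-\rho_0,\rho_0)$.

{\bf b)} Let $u_0,v_0\in C_c^\infty(\R)$ satisfy $\int u_0v_0'\,dx>0$. For
all sufficiently large $b$, system \eqref{kk} has no bounded global weak
solution with data $(bu_0,b^2v_0)$.
\end{thm}

\begin{proof}
{\bf a)} Suppose that such solutions exist for a sequence of Riemann data
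with $[u]\le0$ and $\mu_n^2:=[u]^2+|[w]|\to\infty$. By \eqref{gal}, after
shrinking the rectangles, we may assume that $u_l=w_l=0$ and that the
rectangles are bounded. Fix $n$. Since $u^4+w^2$ is integrable on $Q$, for
large $A$ we have $Q(\rho_0,A)\subset Q$ and $G(r,A)\le1$ for
$\rho_0/N\le r\le\rho_0$. By Lemma \ref{apriori} there is $\rho_n>0$ such
that
\[
G(r,N\mu_n)\le1\qquad\text{for }0<r\le n\rho_n.
\]
Rescale by \eqref{scale} with $A=N\mu_n$ and $\rho=\rho_n$. The rescaled
data are Riemann data with $u_l=w_l=0$, $[u]\le0$ and
$[u]^2+|[w]|=N^{-2}$. Along a subsequence they converge to data with the
same properties. Lemma \ref{compact} then gives a solution of the
$0$-system which contradicts Lemma \ref{identity} (ii).

\medskip
{\bf b)} Choose $\mu_0\ge1$ with $|u_0|\le\mu_0$ and $|w_0|\le\mu_0^2$.
Suppose that bounded global solutions exist along a sequence $b\to\infty$.
Each of them satisfies $G(r,A)\le2A^{-4}\|u^4+w^2\|_\infty\le1$ for all $r$
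if $A$ is large. Lemma \ref{apriori}, with $\mu=b\mu_0$ and $\rho_0$
arbitrarily large, gives $G(r,Nb\mu_0)\le1$ for all $r>0$. Rescale with
$A=Nb\mu_0$ and $\rho=1$. The rescaled data are
$\big((N\mu_0)^{-1}u_0,(N\mu_0)^{-2}v_0\big)$ for every $b$. Lemma
\ref{compact} now gives a solution which contradicts Lemma
\ref{identity} (iii).
\end{proof}

Thus the data of a sufficiently strong singular shock have infinitely many
weak solutions in $L^q_\loc\times L^{q/2}_\loc$ for $3<q<2+\sqrt3$, and
none for $q\ge4$. The range $2+\sqrt3\le q<4$ is not decided here, and the
proof gives no numerical value for $L$. We also do not claim that the
solutions of Theorem \ref{exist} satisfy an entropy inequality.

\section{Appendix}

Theorem \ref{exist} b) requires $e>0$. We show here that a negative deficit
cannot be produced in the same way.

\begin{prop}
Let $u_l\ne u_r$. Suppose that $(u^\sigma,v^\sigma)$ are global weak
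solutions of \eqref{kk}, \eqref{riem} which equal $U_0(x-st)$ for
$|x-st|>\sigma t$, and which converge to \eqref{sing} as distributions in
$t>0$ as $\sigma\to0$. Then $e\ge0$.
\end{prop}

\begin{proof}
Let $f^\sigma=(u^\sigma)^2-v^\sigma$. By the first equation of \eqref{kk},
\[
f^\sigma=u_l^2-v_l-\pa_t\int_{-\infty}^x(u^\sigma-u_l)\,dy.
\]
Hence $f^\sigma$ converges, as a distribution, to a bounded step function.
The non-negative functions $(u^\sigma)^2=f^\sigma+v^\sigma$ then converge
to the sum of a bounded function and $e\,t\,\delta(x-st)$. This forces
$e\ge0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr.,
\emph{Convex integration and the $L^p$ theory of elliptic equations},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 1--50.

\bibitem{CVY} R. M. Chen, A. F. Vasseur and C. Yu,
\emph{Nonuniqueness for continuous solutions to 1D hyperbolic systems},
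arXiv:2407.02927.

\bibitem{CDK} E. Chiodaroli, C. De Lellis and O. Kreml,
\emph{Global ill-posedness of the isentropic system of gas dynamics},
Comm. Pure Appl. Math. 68 (2015), 1157--1190.

\bibitem{DS} V. G. Danilov and V. M. Shelkovich,
\emph{Dynamics of propagation and interaction of $\delta$-shock waves in
conservation law systems}, J. Differential Equations 211 (2005), 333--381.

\bibitem{Far} D. Faraco,
\emph{Milton's conjecture on the regularity of solutions to isotropic
equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003),
889--909.

\bibitem{Gl} J. Glimm,
\emph{Solutions in the large for nonlinear hyperbolic systems of equations},
Comm. Pure Appl. Math. 18 (1965), 697--715.

\bibitem{GJO} M. Goldman, M. Josien and F. Otto,
\emph{New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky
equations}, Comm. Partial Differential Equations 40 (2015), 2237--2265.

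\bibitem{GP} F. Golse and B. Perthame,
\emph{Optimal regularizing effect for scalar conservation laws},
Rev. Mat. Iberoam. 29 (2013), 1477--1504.

\bibitem{HLL} A. Harten, P. D. Lax and B. van Leer,
\emph{On upstream differencing and Godunov-type schemes for hyperbolic
conservation laws}, SIAM Rev. 25 (1983), 35--61.

\bibitem{Hsu} T.-H. Hsu,
\emph{Viscous singular shock profiles for the Keyfitz--Kranzer system},
arXiv:1512.00966.

\bibitem{KM} H. Kalisch and D. Mitrovi\'c,
\emph{Singular solutions of a fully nonlinear $2\times2$ system of
conservation laws}, arXiv:1105.4640.

\bibitem{Key} B. L. Keyfitz,
\emph{Singular shocks: retrospective and prospective},
Confluentes Math. 3 (2011), 445--470.

\bibitem{KK1} B. L. Keyfitz and H. C. Kranzer,
\emph{A viscosity approximation to a system of conservation laws with no
classical Riemann solution}, in Nonlinear Hyperbolic Problems,
Lecture Notes in Math. 1402, Springer, 1989, 185--197.

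\bibitem{KK2} B. L. Keyfitz and H. C. Kranzer,
\emph{Spaces of weighted measures for conservation laws with singular shock
solutions}, J. Differential Equations 118 (1995), 420--451.

\bibitem{KMSX} B. Kleiner, S. M\"uller, L. Sz\'ekelyhidi Jr. and X. Xie,
\emph{Rigidity of Euclidean product structure: breakdown for low Sobolev
exponents}, arXiv:2403.20265.

\bibitem{Kr1} S. G. Krupa,
\emph{Finite time BV blowup for Liu-admissible solutions to $p$-system via
computer-assisted proof}, arXiv:2403.07784.

\bibitem{Kr2} S. G. Krupa,
\emph{The computational ansatz for convex integration of hyperbolic systems
and a resolution of the Strong Trace Conjecture}, arXiv:2609.09353.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak,
\emph{Convex integration for Lipschitz mappings and counterexamples to
regularity}, Ann. of Math. 157 (2003), 715--742.

\bibitem{Ned} M. Nedeljkov,
\emph{Singular shock waves in interactions}, arXiv:math/0606290.

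\bibitem{Sch} S. Schecter,
\emph{Existence of Dafermos profiles for singular shocks},
J. Differential Equations 205 (2004), 185--210.

\bibitem{Sev} M. Sever,
\emph{Distribution solutions of nonlinear systems of conservation laws},
Mem. Amer. Math. Soc. 190 (2007), no. 889.

\bibitem{Sv} V. \v Sver\'ak,
\emph{On Tartar's conjecture},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 405--412.

\bibitem{Tar} L. Tartar,
\emph{Compensated compactness and applications to partial differential
equations}, in Nonlinear Analysis and Mechanics: Heriot--Watt Symposium,
Vol. IV, Pitman, 1979, 136--212.

\end{thebibliography}

\end{document}
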